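\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\sfl}{\operatorname{sf}}
\newcommand{\Tr}{\operatorname{Tr}}

\newtheorem{thrm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem*}{Theorem}

\begin{document}

\title{Homology torsion and topological entropy of Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
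We prove that every Reeb flow on a closed 3-manifold which is not a graph manifold has positive topological entropy. The contact structure is arbitrary and the contact form may be degenerate. More generally, a Reeb flow has positive entropy as soon as it has a link of periodic orbits whose exterior is not a graph manifold. Together with constructions of Geiges, Hedicke and Sa\u{g}lam, this determines the closed 3-manifolds, and the overtwisted contact 3-manifolds, on which all Reeb flows have positive entropy. The proof plays a linear bound for ECH spectral invariants of finite coverings against exponential growth of homology torsion.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this article is to decide on which closed 3-manifolds a Reeb flow can fail to be chaotic. We measure chaos by the topological entropy $h_{top}$, the exponential growth rate of the number of orbit segments that can be told apart at a small scale. By work of Katok \cite{K} and Lima and Sarig \cite{LS}, a smooth non-singular flow in dimension three has positive entropy exactly when it contains a horseshoe.

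\subsection{Basic definitions and main results}

Our 3-manifolds are connected and oriented, and contact structures are positive and co-oriented. We write $\phi_\lambda$ for the Reeb flow of a contact form $\lambda$. A \textit{Reeb orbit} is a closed trajectory of $\phi_\lambda$, possibly multiply covered, and its \textit{action} is its period.

A compact 3-manifold with empty or toral boundary is a \textit{graph manifold} if it can be cut along tori into circle bundles over surfaces. This class is closed under connected sums. By geometrization, a manifold lies outside it precisely when one of its prime summands has a hyperbolic JSJ piece. For a closed manifold $M$ this is equivalent to positivity of the simplicial volume $\|M\|$; see \cite{So}. A link $L\subset M$ is a \textit{graph link} if its exterior is a graph manifold. We allow $L=\emptyset$, which is a graph link if and only if $M$ is a graph manifold. If $L$ consists of Reeb orbits of $\lambda$, we let $N_T(\lambda,L)$ be the number of free homotopy classes of loops in $M\setminus L$ that contain a Reeb orbit of action $\le T$.

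The main theorem of Alves \cite{Al} concerns a contact 3-manifold with a hypertight contact form $\lambda_0$ and a pair of Legendrian knots whose strip Legendrian contact homology is defined and has exponential homotopical growth with weight $a$. It asserts that $h_{top}(\phi_{f\lambda_0})\ge a/\max f$ for all smooth $f>0$. We obtain an inequality of the same form from a hypothesis in which the contact structure plays no role.

\begin{thrm}\label{thm1}
Let $(M,\xi)$ be a closed contact 3-manifold and $\lambda_0$ a smooth contact form on it. Let $L\subset M$ be a transverse link, possibly empty, which is not a graph link. Then there is $a>0$ with the following property. If $\lambda=f_\lambda\lambda_0$ with $f_\lambda>0$ of class $C^2$, and $L$ consists of Reeb orbits of $\lambda$, then
\[
h_{top}(\phi_\lambda)\ge\frac{a}{\max f_\lambda}
\qquad\text{and}\qquad
\limsup_{T\to\infty}\frac{\log N_T(\lambda,L)}{T}\ge\frac{a}{\max f_\lambda}.
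\]
In particular, if $M$ is not a graph manifold, then every Reeb flow of every contact structure on $M$ has positive topological entropy.
\end{thrm}

Thus every link of periodic orbits of a Reeb flow with zero entropy is a graph link. For instance, a Reeb flow on $S^3$ with a periodic orbit that is a hyperbolic knot has positive entropy. The second main result shows that the hypothesis on $M$ is optimal, and it settles the overtwisted case.

\begin{thrm}\label{thm2}
Let $M$ be a closed 3-manifold.
\begin{enumerate}
\item $M$ carries a Reeb flow with zero topological entropy if and only if $M$ is a graph manifold.
\item If $(M,\xi)$ has a Reeb flow with zero topological entropy, then the Poincar\'e dual of the Euler class $e(\xi)$ is represented by a graph link.
\item If $\xi$ is overtwisted, the converse of \textup{(2)} holds as well.
\end{enumerate}
\end{thrm}

The existence statements in (1) and (3) are due to Geiges, Hedicke and Sa\u{g}lam \cite{GHS1,GHS2}; our contribution is the obstructions. It is asked at the end of \cite{Al} whether there is an overtwisted contact 3-manifold all of whose Reeb flows have positive entropy. Theorem \ref{thm2} answers this affirmatively and lists all such manifolds.

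\subsection{Related developments}

\begin{itemize}
\item Contact structures all of whose Reeb flows have positive entropy were found on unit cotangent bundles by Macarini and Schlenk \cite{MS}, and then on many 3-manifolds by Alves \cite{Al,Al2,Al3} and by Alves, Colin and Honda \cite{ACH}. The 3-dimensional examples are all tight. Theorem 2 of \cite{Al} treats special contact structures on manifolds with a pseudo-Anosov piece. Theorem \ref{thm1} extends its conclusion about entropy to all contact structures on those manifolds.
\item The closest earlier result is due to Colin, Dehornoy and Rechtman \cite[Theorem 1.3]{CDR}. If $M$ is not a graph manifold, they prove that the entropy is positive on a $C^1$-neighbourhood of the set of non-degenerate Reeb vector fields. This gives an open and dense set of Reeb flows. Positive entropy is now known to be generic on every closed contact 3-manifold \cite{CDHR}, so it is the remaining flows that distinguish one manifold from another. Theorem \ref{thm1} covers all of them and gives a uniform lower bound. Our method is independent of broken book decompositions.
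\item Alves and Pirnapasov \cite{AP} introduced transverse links that force entropy and gave a criterion in terms of contact homology. By Theorem \ref{thm1}, every transverse link which is not a graph link forces entropy.
\item Exponential growth of homology torsion in coverings of hyperbolic 3-manifolds is predicted by Bergeron and Venkatesh \cite{BV}; see also \cite[Question 1]{Ru}. We do not assume any such conjecture. A weaker property suffices, and we prove it in Section \ref{sec:torsion}.
\end{itemize}

\subsection{Geometric idea of the proof of Theorem \ref{thm1}}

Suppose that $L=\emptyset$, and let $Y\to M$ be a covering of large degree $d$. By Taubes' proof of the Weinstein conjecture \cite{T1}, every class in a certain coset of $\Tors H_1(Y)$ is a sum of Reeb orbits. We show that the total action of these orbits can be taken $\le\kappa d$, with $\kappa$ independent of $Y$.

Imagine now that $Y$ has no short essential loops, and that $\Tors H_1(Y)$ has $e^{cd}$ elements. The Reeb orbits that matter in homology are then all long. If the number of homotopy classes of Reeb orbits in $M$ grew subexponentially, long orbits of total action $\le\kappa d$ could represent only $e^{o(d)}$ homology classes. This is a contradiction. The argument counts homology classes rather than orbits, so degenerate and contractible orbits do no harm.

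It is enough for the two properties of $Y$ to hold in a quotient of the fundamental group. We arrange them for one explicit group, and transfer them to $M$ by Sun's virtual domination theorem \cite{Su}. The case $L\neq\emptyset$ follows by taking a branched covering.

\subsection{Structure of the paper}

Section \ref{sec:action} proves the action bound and Section \ref{sec:torsion} constructs the coverings. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec:growth} and \ref{sec:thm2}, and Section \ref{sec:remarks} says what remains open. Three spectral estimates are proved in the Appendix.

\section{Reeb orbits in finite coverings}\label{sec:action}

An \textit{orbit set} is a finite, possibly empty, sum of Reeb orbits. Its action and homology class are defined additively. On a closed contact 3-manifold $(Y,\xi)$ we call $\Gamma\in H_1(Y)$ \textit{admissible} if $c_1(\xi)+2\PD(\Gamma)$ is torsion. Since $Y$ is spin, $c_1(\xi)$ is divisible by two. Hence the admissible classes form a coset of $\Tors H_1(Y)$, and one of them satisfies $c_1(\xi)+2\PD(\Gamma)=0$. Lifts to a covering are denoted by the same symbols as the original objects.

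\begin{prop}\label{prop:action}
Let $\lambda_0$ be a smooth contact form on a closed 3-manifold $M$. There is $\kappa>0$ with the following property. Let $Y\to M$ be a connected covering of finite degree $d$, let $\Gamma\in H_1(Y)$ be admissible, and let $f:M\to(0,\infty)$ be of class $C^{1,1}$. Then $f\lambda_0$ has an orbit set in $Y$ of class $\Gamma$ and action at most $\kappa d\max f$.
\end{prop}

\subsection{ECH spectral invariants}

We use embedded contact homology with $\Z/2$ coefficients. For a non-degenerate contact form $\lambda$ and $0\ne\sigma\in ECH(Y,\xi,\Gamma)$, the spectral invariant $c_\sigma(Y,\lambda)$ is the least action needed to represent $\sigma$. It is the action of an orbit set of class $\Gamma$. It is monotone and homogeneous in $\lambda$, so $c_\sigma(Y,f\lambda)\le c_\sigma(Y,\lambda)\max f$; see \cite[Sections 1.1 and 2]{CHR} and \cite[Lemma 4.2]{Hu}.

\begin{prop}\label{prop:spectral}
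Let $\lambda$ be a non-degenerate contact form on $M$. There is $C>0$ such that, for all $Y$, $d$ and $\Gamma$ as above, some non-zero $\sigma\in ECH(Y,\xi,\Gamma)$ satisfies $c_\sigma(Y,\lambda)\le Cd$.
\end{prop}

\textit{Proof of Proposition \ref{prop:action}, given Proposition \ref{prop:spectral}:} After changing $\kappa$ we may assume that $\lambda_0$ is non-degenerate. If $f$ is smooth and $f\lambda_0$ is non-degenerate, the claim follows from the properties just listed. In general, approximate $f$ in $C^1$ by functions of this kind. The Reeb vector fields converge uniformly, and their periods have a common positive lower bound. The orbit sets obtained in $Y$ therefore have boundedly many terms. By the Arzel\`a--Ascoli theorem a subsequence converges to the required orbit set. \qed

\medskip

The rest of this section proves Proposition \ref{prop:spectral}. We follow the max-min method of Taubes \cite{T1}, in the form given to it in \cite{CHR}. The estimates used there involve the Green's function on 1-forms, which is not controlled in coverings. We replace them by the local estimate of Proposition \ref{prop:sf}.

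\subsection{The Seiberg--Witten equations}\label{sec:sw}

Take a metric with $|\lambda|=1$ and $*d\lambda=2\lambda$ as in \cite[Section 2.1]{CHR}, and let $V$ be the volume of $Y$. We use the conventions of \cite{KM}. Let $S$ be the spinor bundle of the spin$^c$ structure $\mathfrak{s}_\xi+\PD(\Gamma)$. Its Clifford multiplication $\rho$ satisfies $\rho(*\alpha)=-\rho(\alpha)$ on 1-forms. A spin$^c$ connection $B$ induces a connection $B^t$ on $\det S$. As $\Gamma$ is admissible, we can fix $B_0$ with $B_0^t$ flat. Put
\[
w=\tfrac12*F_{B^t},\qquad
\CS(B)=-\frac18\int(B^t-B_0^t)\wedge F_{B^t},\qquad
E(B)=\frac i2\int\lambda\wedge F_{B^t}.
\]
For a spinor $\Psi$, define the imaginary 1-form $q(\Psi)$ by $\langle b,q(\Psi)\rangle=\frac12\langle\rho(b)\Psi,\Psi\rangle$, so that $|q(\Psi)|=\frac12|\Psi|^2$. For $r\ge1$ and a real 1-form $\nu$ consider the functional
\[
\cL_r(B,\Psi)=\CS(B)-\frac r2E(B)-\frac i2\int\nu\wedge F_{B^t}+\frac12\int\langle D_B\Psi,\Psi\rangle .
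\]
Its critical points are the solutions of
\begin{equation}\label{eq:sw}
w+q(\Psi)+ir\lambda+i*d\nu=0,\qquad D_B\Psi=0.
\end{equation}

These are the equations of \cite[Section 2.1]{CHR}. In the notation used there, $B^t=A_0+2A$, $\Psi=\sqrt{2r}\,\psi$ and $\nu=-\mu-\mu_0$. Here $\mu$ is a generic 1-form and $\mu_0$ is a primitive of the exact form $*\bar\omega-\frac i2F_{A_0}$. The metric and $\mu_0$ can be lifted from $M$. We then perturb the almost complex structure, and choose $\mu$, so that the genericity conditions of \cite{CHR} hold on $Y$. These changes can be made as small as we like in $C^\infty$. So the injectivity radius is bounded below, and the curvature, $\nu$ and their derivatives are bounded, independently of $Y$. Our $E$ differs from the energy of \cite{CHR} by the constant $\frac i2\int\lambda\wedge F_{A_0}=O(V)$, and $\cL_r$ differs from the functional used there by an affine function of $r$.

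\textbf{Convention:} in this section $C$ and $O(\cdot)$ denote bounds that do not depend on $Y$, $\Gamma$, $r$ or the solution. Note that $V$ is comparable to $d$.

The extended Hessian at $(B,\Psi)$ acts on sections of $(iT^*Y\oplus i\R)\oplus S$ by
\[
\cH(B,\Psi)=\begin{pmatrix}\mathcal{S}&T^*\\ T&D_B\end{pmatrix},\qquad
\begin{aligned}\mathcal{S}(b,c)&=(*db-dc,\,-d^*b),\\ T(b,c)&=\rho(b)\Psi+c\Psi.\end{aligned}
\]
For self-adjoint operators $H,H'$ let $\sfl(H,H')$ be the net number of eigenvalues that pass from $(-\infty,0)$ to $[0,\infty)$ along the segment from $H$ to $H'$. Let $\nn(H,\Lambda)$ be the number of eigenvalues of $H$ in $[-\Lambda,\Lambda]$. Multiplicities are counted over $\R$. Set
\[
\gr(B,\Psi)=-\sfl\big(\cH(B_0,0),\cH(B,\Psi)\big).
\]
We grade monopole Floer homology so that a non-degenerate irreducible solution has degree $\gr(B,\Psi)$. We use the following facts.

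\textbf{(F1)} \cite[Sections 14.4, 22 and 35.1]{KM}. For $r$ outside a discrete set, and after an arbitrarily small further perturbation, one has complexes $\widehat C=C^o\oplus C^u$ and $\overline C=C^s\oplus C^u$. The generators of $C^o$ are irreducible, and those of $C^s$ and $C^u$ are reducible. Each generator lies over a configuration as close as we wish to a solution $(B,\Psi)$ of \eqref{eq:sw}. Up to an error $O(1+\dim\ker\cH(B,\Psi))$, its degree is equal to $\gr(B,\Psi)$ in $C^o$, at least $\gr(B,0)$ in $C^s$, and at most $\gr(B,0)$ in $C^u$. The homology $\overline{HM}$ of $\overline C$ is non-zero and 2-periodic.

\textbf{(F2)} \cite{T2}, \cite[Section 2.5, Lemma 2.5 and Proposition 2.6]{CHR}. The group $ECH(Y,\xi,\Gamma)$ is isomorphic to the cohomology $\widehat{HM}{}^*$ of $\widehat C$. Let $\sigma\ne0$ correspond to a class of degree $k$, and suppose that for $r\ge r_0$ the complex $\widehat C$ has no reducible generator of degree $\ge k$. Then for $r>r_0$ outside a discrete set there are irreducible solutions $(B_r,\Psi_r)$ of degree $k$ such that $\ell(r)=\cL_r(B_r,\Psi_r)$ extends to a continuous, piecewise smooth function, and
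\[
\ell'(r)=-\tfrac12E(B_r),\qquad 2\pi c_\sigma(Y,\lambda)=\lim_{r\to\infty}E(B_r)+O(V).
\]

\subsection{Estimates that are uniform in coverings}

\begin{lemma}\label{lem:apriori}
There is a uniform constant $C_1$ such that every solution of \eqref{eq:sw} satisfies, with $\cE=E(B)+C_1V$,
\[
V\le\cE\le CrV,\quad |\Psi|^2\le Cr,\quad \int\big(|\nabla\Psi|^2+|w|^2\big)\le2r\cE,\quad \Vol\{|\Psi|^2\le r\}\le\frac{C\cE}r .
\]
\end{lemma}

\textit{Proof:} With $\Delta=d^*d$ and $q=q(\Psi)$, the Weitzenb\"ock formula gives
\[
\tfrac12\Delta|\Psi|^2+|\nabla\Psi|^2=-\tfrac14\mathrm{scal}\,|\Psi|^2+2\langle w,q\rangle .
\]
Eliminating $w$ by \eqref{eq:sw}, we see that the right side is at most $-2|q|^2+2(r+C)|q|$. The maximum principle gives $|\Psi|^2\le Cr$, hence $|w|\le Cr$ and $|E|\le CrV$. Next eliminate $q$ instead, and integrate. Since $E=-\int\langle w,i\lambda\rangle$, we get
\[
\int\big(|\nabla\Psi|^2+2|w|^2\big)\le2rE+CrV .
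\]
For large $C_1$ this proves the first and third claims. Where $|\Psi|^2\le r$, equation \eqref{eq:sw} gives $|w|\ge r/2-C$. For $r\ge 4C$ the last claim therefore follows from the third. For smaller $r$ it follows from $V\le\cE$. \qed

\medskip

By H\"older's inequality,
\begin{equation}\label{eq:holder}
\int|w|\le Cr^{1/2}\cE,\qquad\int\big(1+|w|+|\nabla\Psi|\big)^{7/4}\le Cr^{7/8}\cE .
\end{equation}

The next three lemmas are proved in the Appendix. They hold on any closed Riemannian 3-manifold. Their constants depend only on \textit{bounds on the geometry}, that is, a lower bound for the injectivity radius and upper bounds for the curvature and finitely many of its derivatives.

\begin{lemma}\label{lem:count}
Let $H$ be a self-adjoint elliptic operator on a Euclidean bundle of rank $\le8$ with a metric connection $\nabla$. If $H^2-\Lambda^2\ge\nabla^*\nabla-W$ for a bounded function $W\ge0$, then $\nn(H,\Lambda)\le C\int(1+W)^{7/4}$.
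\end{lemma}

\begin{lemma}\label{lem:perturb}
Let $H$ be self-adjoint with compact resolvent and let $\Lambda>0$. If $K$ is symmetric and $\|K\varphi\|\le\frac13(\|H\varphi\|+\Lambda\|\varphi\|)$ for all $\varphi$, then $|\sfl(H,H+K)|\le\nn(H,\Lambda)$.
\end{lemma}

\begin{lemma}\label{lem:dirac}
Every spin$^c$ connection $B$ satisfies
\[
\Big|\sfl(D_{B_0},D_B)-\frac{\CS(B)}{2\pi^2}\Big|\le C\int\big(1+|F_{B^t}|^{7/4}\big).
\]
\end{lemma}

The following estimate should be compared with the bounds $O(r^{31/16})$ of \cite[Proposition 5.1]{T1} and $O(r^{3/2})$ of \cite{CS}, which concern a fixed manifold. What we need is that it is linear in $\cE$ and sublinear in $r$.

\begin{prop}\label{prop:sf}
Every solution of \eqref{eq:sw} satisfies
\[
\big|\CS(B)+2\pi^2\gr(B,\Psi)\big|+\dim\ker\cH(B,\Psi)\le Cr^{9/10}\cE .
\]
\end{prop}

\textit{Proof:} Write $H_\tau=\cH(B,\tau\Psi)=H_0+\tau\mathcal{T}$ for $\tau\in[0,1]$. We have $\sfl(\cH(B_0,0),H_0)=\sfl(D_{B_0},D_B)$. By Lemma \ref{lem:dirac} and \eqref{eq:holder}, it remains to bound $\sfl(H_0,H_1)$ and $\dim\ker H_1$.

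The map $T$ goes between real bundles of rank four, and $|T(b,c)|=|(b,c)|\,|\Psi|$. Hence $\mathcal{T}^2=|\Psi|^2$, and $\|\mathcal{T}\|\le C\sqrt r$. The Leibniz rule gives
\[
D_BT(b,c)=\big(-\rho(*db)+d^*b+\rho(dc)\big)\Psi+O\big(|\nabla\Psi|\,|(b,c)|\big),
\]
and the first term on the right is $-T\mathcal{S}(b,c)$. So $H_0\mathcal{T}+\mathcal{T}H_0$ is a bundle endomorphism of size $O(|\nabla\Psi|)$. Together with the Weitzenb\"ock formulas for $\mathcal{S}^2$ and $D_B^2$, this yields
\begin{equation}\label{eq:square}
H_\tau^2\ge\nabla^*\nabla+\tau^2|\Psi|^2-C\big(1+|w|+|\nabla\Psi|\big).
\end{equation}

By \eqref{eq:square}, \eqref{eq:holder} and Lemma \ref{lem:count}, we have $\nn(H_0,\Lambda)\le Cr^{7/8}\cE$ for bounded $\Lambda$. As $r^{-1/2}\mathcal{T}$ is uniformly bounded, Lemma \ref{lem:perturb} gives $|\sfl(H_0,H_{r^{-1/2}})|\le Cr^{7/8}\cE$.

For $\tau\ge r^{-1/2}$, apply Lemma \ref{lem:count} with $\Lambda=\tau\sqrt r$ and
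\[
W=r\,\mathbf{1}_{\{|\Psi|^2\le r\}}+C\big(1+|w|+|\nabla\Psi|\big).
\]
By Lemma \ref{lem:apriori} and \eqref{eq:holder},
\[
\nn(H_\tau,\tau\sqrt r)\le C\big(r^{7/4}\cdot\cE/r+r^{7/8}\cE\big)\le Cr^{7/8}\cE .
\]
For $\tau=1$ this bounds the kernel. By Lemma \ref{lem:perturb} it also bounds $|\sfl(H_\tau,H_{\tau'})|$ whenever $\tau\le\tau'\le(1+c)\tau$, for a small uniform $c>0$. We get from $r^{-1/2}$ to $1$ in $O(1+\log r)$ such steps, and $r^{7/8}(1+\log r)\le Cr^{9/10}$. \qed

\subsection{Proof of Proposition \ref{prop:spectral}}

\textbf{Step 1: reducible solutions.} For a reducible solution, $B-B_0$ is the sum of $-i(\frac r2\lambda+\nu)$ and a closed form. So $\CS(B)=\frac14r^2V+O(rV)$. Since $\cE\le CrV$, Proposition \ref{prop:sf} gives
\begin{equation}\label{eq:red}
\Big|\gr(B,0)+\frac{r^2V}{8\pi^2}\Big|+\dim\ker\cH(B,0)\le Cr^{19/10}V .
\end{equation}

\textbf{Step 2: a class of degree $O(V)$.} Fix $r\in[1,2]$ for which the complexes are defined. All solutions have $\cE\le CV$ and $\cL_r=\CS(B)+O(V)$. By (F1), Proposition \ref{prop:sf} and Step 1:
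\begin{itemize}
\item an irreducible generator of degree $j$ has $\cL_r=-2\pi^2j+O(V)$;
\item every reducible generator has $\cL_r=O(V)$;
\item $C^s$ vanishes in degrees below $-CV$.
\end{itemize}
Hence there is a uniform $C_2$ such that, in degrees $\le -C_2V+3$, the group $C^s$ vanishes and every irreducible generator has larger $\cL_r$ than every reducible one. The differential counts downward gradient trajectories of a small perturbation of $\cL_r$. So its component $\partial^u_o:C^u\to C^o$ vanishes in this range.

Let $k\le-C_2V$, and let $z\in C^u$ have degree $k$ and be a cycle of $\overline C$. The formulas of \cite[Section 22]{KM} for the differential of $\widehat C$ and for the chain map $p:\widehat C\to\overline C$ read, modulo two,
\[
\widehat\partial z=\big(\partial^u_oz,\ \bar\partial^u_uz+\bar\partial^s_u\partial^u_sz\big)=0,\qquad p(z)=(\partial^u_sz,\ z)=z .
\]
Thus $p_*$ maps $\widehat{HM}_k$ onto $\overline{HM}_{k-1}$. As $\overline{HM}$ is non-zero and 2-periodic, we find $k$ with $|k|\le CV$ and $\widehat{HM}_k\neq0$. The dual group $\widehat{HM}{}^k$ is then non-zero, and we let $\sigma$ correspond to a non-zero element of it.

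\textbf{Step 3: the energy stays $O(V)$.} By \eqref{eq:red} and (F1) there is a uniform $r_0$ such that for $r\ge r_0$ all generators of $C^u$ have degree $<k$. So (F2) applies. Write $E$ and $\cE$ for the values at $(B_r,\Psi_r)$. Proposition \ref{prop:sf}, \eqref{eq:holder} and $|k|\le C\cE$ give
\[
\Big|\ell(r)+\frac r2E\Big|\le|\CS(B_r)|+C\int|w|\le Cr^{9/10}\cE .
\]
The function $v(r)=C_1V-2\ell(r)/r$ is continuous and piecewise smooth, and
\[
v-\cE=-\frac2r\Big(\ell+\frac r2E\Big),\qquad v'=\frac2{r^2}\Big(\ell+\frac r2E\Big).
\]
After increasing $r_0$ uniformly, we obtain $\cE/2\le v\le2\cE$ and $|v'|\le Cr^{-11/10}v$ for $r>r_0$. For $r\le r_0+1$ we have $v\le CV$ by Lemma \ref{lem:apriori}. Since $r^{-11/10}$ is integrable, Gronwall's inequality gives $v\le CV$ for all $r>r_0$. Hence $E(B_r)\le CV$, and $c_\sigma(Y,\lambda)\le CV\le Cd$ by (F2). \qed

\section{Coverings with exponential torsion growth}\label{sec:torsion}

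\begin{prop}\label{prop:torsion}
There are a finitely presented group $G$ and subgroups $G_n$ of finite index $d_n$ with the following properties.
\begin{itemize}
\item[(a)] Each non-trivial conjugacy class of $G$ meets only finitely many $G_n$.
\item[(b)] Every closed 3-manifold $M$ with $\|M\|>0$ has a finite covering $M_0$ and an epimorphism $\Theta:\pi_1(M_0)\to G$ such that the following holds. If $M_n\to M_0$ is the covering with group $\Theta^{-1}(G_n)$, then the image of $\Tors H_1(M_n)$ in $H_1(G_n)$ has at least $2^{d_n/2}$ elements.
\end{itemize}
\end{prop}

The hypothesis on $M$ enters only through the following result \cite[Theorem 1.2]{Su}, whose hyperbolic case is due to Liu and Sun \cite{LiS}.

\begin{theorem*}[Sun]
Let $M$ and $N$ be closed oriented 3-manifolds with $\|M\|>0$. Then some finite covering of $M$ admits a map of degree one to $N$.
\end{theorem*}

\subsection{The group $G$}

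Let $k=200$ and put
\[
F=\langle a_1,\dots,a_k,y\mid ya_1ya_2\cdots ya_k\rangle,\qquad
G=\langle F,s\mid[s,a_1],\dots,[s,a_k]\rangle .
\]
Let $x_0=1$ and $x_j=ya_1\cdots ya_j$. Then $F$ is free with basis $y,x_1,\dots,x_{k-1}$. Let $X\subset Z$ be the presentation complexes of $F$ and $G$, and let $R\subset X$ be the wedge of the circles $a_1,\dots,a_k$. The generators $a_i,s$ and the commutator relations span a subcomplex $P=R\times S^1$. We have $Z=X\cup P$ and $X\cap P=R$. Let $p:G\to F$ be the retraction that kills $s$, and let $\deg_s:G\to\Z$ be the exponent sum of $s$.

\begin{lemma}\label{lem:subgroups}
For every finite set $\mathcal{D}\subset G\setminus\{1\}$ there are a normal subgroup $K\subset G$ of finite index, disjoint from $\mathcal{D}$, and an integer $m\ge0$ such that
\[
p(K)=K\cap F,\qquad s^{2^m}\in K,\qquad\deg_s(K)\subset2^m\Z .
\]
\end{lemma}

\textit{Proof:} Let $A=\langle a_1,\dots,a_k\rangle\subset F$. The presentation shows that $G=\Phi\rtimes F$, where $\Phi$ is free on the elements $s_{gA}=gsg^{-1}$ with $gA\in F/A$. For a normal subgroup $H\subset F$ of finite index, let $\Phi_0$ be the free group on the finite set $F/AH$. Let $\Phi_{j+1}$ be the subgroup generated by the squares in $\Phi_j$. These subgroups are characteristic, have finite index and intersect trivially. Define $K$ as the kernel of
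\[
G\to(\Phi_0/\Phi_m)\rtimes(F/H).
\]
It has the three displayed properties, with $K\cap F=H$.

Write each element of $\mathcal{D}$ as $ug$ with $u\in\Phi$ and $g\in F$. Choose $H$ to avoid those $g$ which are non-trivial. By M.~Hall's theorem \cite{Ha}, the finitely generated subgroup $A$ is closed in the profinite topology of $F$. So we can also arrange that the finitely many cosets $hA$ which occur in the reduced words $u$ stay distinct in $F/AH$. Each $u\ne1$ then has non-trivial image in $\Phi_0$, and this image lies outside $\Phi_m$ for large $m$. \qed

\subsection{A sign character with large determinant}

Subscripts denote coverings and preimages in them, and $\Z_\varepsilon$ is the local system given by a character $\varepsilon$ with values $\pm1$. The averaging in the next proof is the device of Godsil and Gutman \cite{GG}.

\begin{lemma}\label{lem:signs}
Let $H\subset F$ be normal of index $t<\infty$. There is a character $\varepsilon:H\to\{\pm1\}$ such that $C_*(X_H,R_H;\Z_\varepsilon)$ is a complex $\Z^t\to\Z^t$ in degrees $2$ and $1$, whose determinant has absolute value at least $8^t$.
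\end{lemma}

\textit{Proof:} Let $Q=F/H$, and choose signs $\varepsilon(g,j)$ for $g\in Q$ and $1\le j<k$. Since $y,x_1,\dots,x_{k-1}$ is a free basis, the rules
\[
(g,\pm1)\cdot y=(gy,\pm1),\qquad(g,\pm1)\cdot x_j=(gx_j,\pm\varepsilon(g,j))
\]
define an action of $F$ on $Q\times\{\pm1\}$, and so a character $\varepsilon$ of $H$. The cells of $X$ outside $R$ are the edge $y$ and one 2-cell. The boundary of the 2-cell runs over $y$ after each of the prefixes $x_0,\dots,x_{k-1}$. So the relative differential is
\[
\partial_\varepsilon\, e_g=e_g+\sum_{j=1}^{k-1}\varepsilon(g,j)\,e_{gx_j}.
\]
Expand $\det\partial_\varepsilon$ as a polynomial in the signs. There is one term for each function $j:Q\to\{0,\dots,k-1\}$ such that $g\mapsto gx_{j(g)}$ is bijective, and different functions give different square-free monomials. The average of $(\det\partial_\varepsilon)^2$ over all choices of signs is therefore the number of these functions. This number is the permanent of a non-negative $t\times t$ matrix whose row and column sums equal $k$. By the van der Waerden inequality, proved by Egorychev \cite{Eg} and Falikman, it is at least
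\[
k^t\,t!/t^t\ge(k/e)^t\ge64^t .
\]
Some choice of signs does at least as well as the average. \qed

\subsection{Proof of Proposition \ref{prop:torsion}}

\textbf{Step 1: the subgroups.} Apply Lemma \ref{lem:subgroups} to the non-trivial elements of word length $\le n$. Put $H=K\cap F$ and $I=[G:K]$, and take $\varepsilon$ from Lemma \ref{lem:signs}. Define a character of $K$ by
\[
\chi(g)=\varepsilon(p(g))\,(-1)^{\deg_s(g)/2^m},
\]
and let $G_n=\ker\chi$. As $\chi(s^{2^m})=-1$, we have $d_n=2I$. Property (a) holds because $K$ is normal and contains $G_n$.

\textbf{Step 2: twisted homology of $Z_K$.} Each component of $P_K$ is aspherical. Its fundamental group has a central element, given by a conjugate of $s^{2^m}$, on which $\chi=-1$. A central element acts trivially on group homology, so
\begin{equation}\label{eq:killed}
2\cdot H_*(P_K;\Z_\chi)=0 .
\end{equation}
The components of the preimage of $X$ have fundamental groups $gHg^{-1}$, on which $\chi(ghg^{-1})=\varepsilon(p(g)hp(g)^{-1})$. So each of them, with its local system, is isomorphic to $(X_H,\Z_\varepsilon)$. Hence $C_*(Z_K,P_K;\Z_\chi)$ is a sum of $I/[F:H]$ copies of the complex in Lemma \ref{lem:signs}. Its only homology is the finite group
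\[
\mathcal{Q}=H_1(Z_K,P_K;\Z_\chi),
\]
which has $I$ generators and order at least $8^I$. With \eqref{eq:killed} we conclude that $H_*(Z_K;\Q_\chi)=0$, and that the image of $H_1(Z_K;\Z_\chi)$ in $\mathcal{Q}$ contains $2\mathcal{Q}$.

\textbf{Step 3: one 3-manifold.} Let $W\simeq Z$ be a compact oriented 4-manifold built from handles of index $\le2$ according to the presentation of $G$, and let $N=\partial W$. As $W$ arises from $N$ by attaching handles of index $\ge2$, the maps $\pi_1(N)\to G$ and $H_1(N_K;\Z_\chi)\to H_1(Z_K;\Z_\chi)$ are onto. Step 2 and Lefschetz duality give $H_*(W_K,N_K;\Q_\chi)=0$. Hence $H_*(N_K;\Q_\chi)=0$, and $H_1(N_K;\Z_\chi)$ is finite.

Let $N_n\to N_K$ and $Z_n\to Z_K$ be the double coverings defined by $\chi$. The transfer and the projection give maps
\[
H_1(N_K;\Z_\chi)\to H_1(N_n)\to H_1(N_K;\Z_\chi)
\]
whose composition is multiplication by two, and the first map takes values in $\Tors H_1(N_n)$. There are compatible maps for $Z$. It follows that the image of $\Tors H_1(N_n)$ in $H_1(Z_n)=H_1(G_n)$ projects onto a subgroup of $H_1(Z_K;\Z_\chi)$ containing $2H_1(Z_K;\Z_\chi)$. It therefore maps onto a subgroup of $\mathcal{Q}$ containing $4\mathcal{Q}$, and
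\[
|4\mathcal{Q}|\ge8^I/4^I=2^{d_n/2}.
\]

\textbf{Step 4: all 3-manifolds.} Sun's theorem gives a finite covering $M_0\to M$ and a map $M_0\to N$ of degree one. This map is onto on fundamental groups, and we let $\Theta$ be the composition $\pi_1(M_0)\to\pi_1(N)\to G$. The lifted map $M_n\to N_n$ also has degree one. By Poincar\'e duality, $H_1(M_n)\to H_1(N_n)$ is a split surjection, so it is onto on torsion subgroups. Property (b) now follows from Step 3. \qed

\section{Growth of Reeb orbits and lower bounds for $h_{top}$}\label{sec:growth}

\subsection{The case of the empty link}

\begin{prop}\label{prop:growth}
Let $\lambda_0$ be a smooth contact form on a closed 3-manifold $M$ with $\|M\|>0$. There is $a>0$ such that, for all $\lambda=f\lambda_0$ with $f>0$ of class $C^{1,1}$,
\[
h_{top}(\phi_\lambda)\ge\limsup_{T\to\infty}\frac{\log N_T(\lambda,\emptyset)}T\ge\frac a{\max f}.
\]
\end{prop}

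\textit{Proof:} Take $M_0$, $\Theta$ and $M_n$ from Proposition \ref{prop:torsion}. Let $\kappa$ be the constant of Proposition \ref{prop:action} for $(M_0,\lambda_0)$, and put $b=\kappa\max f$. For a non-trivial conjugacy class $c$ of $G$, let $A(c)\in(0,\infty]$ be the least action of a Reeb orbit in $M_0$ which $\Theta$ sends to $c$. For each $T$, only finitely many $c$ have $A(c)\le T$. By property (a), the numbers
\[
T_n=\inf\{A(c): c\ne\{1\},\ c\cap G_n\neq\emptyset\}
\]
tend to infinity.

Every admissible class of $M_n$ is represented by an orbit set of action $\le bd_n$. The admissible classes form a coset of $\Tors H_1(M_n)$. By property (b), these orbit sets have at least $2^{d_n/2}$ different images in $H_1(G_n)$.

We now bound the number of images from above. A Reeb orbit in $M_n$ determines a conjugacy class of $G_n$. If this class is trivial, the orbit contributes nothing to $H_1(G_n)$. Otherwise the class lies in a class $c$ of $G$ with $A(c)\ge T_n$, and the orbit has action at least $A(c)$. Each $c$ contains at most $d_n$ classes of $G_n$; give each of them the weight $A(c)$. The image of an orbit set is then determined by a multiset of such classes of total weight $\le bd_n$. The generating function of these multisets gives, for every $u>0$,
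\[
2^{d_n/2}\le e^{ubd_n}\prod_{c\,:\,A(c)\ge T_n}\big(1-e^{-uA(c)}\big)^{-d_n}.
\]
Suppose that $\sum_ce^{-uA(c)}$ converges. Taking $d_n$-th roots and letting $n\to\infty$, we find $\sqrt2\le e^{ub}$. The series therefore diverges for $u<(\log2)/(2b)$, which means that
\[
\limsup_{T\to\infty}\frac1T\log\#\{c:A(c)\le T\}\ge\frac{\log2}{2b}.
\]
A free homotopy class of $M$ is the image of at most $\deg(M_0\to M)$ classes of $M_0$. This proves the second inequality with $a=(\log2)/(2\kappa)$.

The first inequality is standard; compare \cite{Al2}. There is $\delta>0$ such that two closed orbits are freely homotopic if their periods differ by at most $\delta$ and they stay $\delta$-close for a full period. Choose one orbit of action $\le T$ in each of the $N_T$ classes. At least $N_T\,\delta/(T+\delta)$ of them have periods in a common interval of length $\delta$, and their initial points form a $(T,\delta)$-separated set. \qed

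\subsection{Branched coverings}

Let $M_L$ be the exterior of a link $L\subset M$. A finite covering of $M_L$ extends to a branched covering $\widehat M\to M$, by Dehn filling along the curves that cover meridians.

\begin{lemma}\label{lem:branched}
If $L$ is not a graph link, the covering can be chosen so that $\|\widehat M\|>0$.
\end{lemma}

\textit{Proof:} If $M_L$ has a closed hyperbolic summand, then so does $M$, and the trivial covering works. Otherwise the interior of $M_L$ contains a $\pi_1$-injective compact hyperbolic piece $U$ with toral boundary. Fix disjoint cusp neighbourhoods in $U$. Only finitely many essential loops on the cusp tori have length $\le2\pi$, up to homotopy. The group $\pi_1(M_L)$ is residually finite, by \cite{He} and geometrization. So there is a finite regular covering of $M_L$ to which none of these loops lifts. Let $U'\subset\widehat M$ be a component of the preimage of $U$.

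All slopes on $\partial U'$ are longer than $2\pi$. By the $2\pi$-theorem \cite{BH} and geometrization, every manifold $U''$ obtained by Dehn filling some boundary tori of $U'$ is hyperbolic. We show that any closed 3-manifold $Y$ containing such a $U''$ has $\|Y\|>0$, by induction on the number of components of $\partial U''$. Simplicial volume is additive under connected sums and under gluing along incompressible tori \cite{So}. So the claim holds if $\partial U''$ is empty or incompressible in $Y$.

Otherwise $\partial U''$ has a compressing disc, which must lie outside $U''$. The union of $U''$ with a neighbourhood of this disc is a Dehn filling of $U''$ with a ball removed. Cut $Y$ along the boundary sphere of that ball and cap off. We obtain a closed manifold $Y'$ that contains the filling, with $\|Y'\|\le\|Y\|$. By induction $\|Y'\|>0$. \qed

\subsection{Proof of Theorem \ref{thm1}}

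Each component of $L$ has a neighbourhood in which $\xi=\ker(d\theta+|z|^2d\arg z)$, where $\theta\in\R/2\pi\Z$ and $z$ lies in a small disc in $\mathbb{C}$. Changing $\lambda_0$ only affects the constant $a$, so we may assume that $\lambda_0=d\theta+|z|^2d\arg z$ there. Since $L$ consists of Reeb orbits of $\lambda$, the function $f=f_\lambda$ has vanishing derivatives in the $z$-directions along $L$.

Let $\pi:\widehat M\to M$ be given by Lemma \ref{lem:branched}. Near each component of $\widehat L=\pi^{-1}(L)$ we define $\pi$, in solid torus coordinates $(\theta',\zeta)$, by
\[
\theta=l\theta',\qquad|z|=|\zeta|,\qquad\arg z=m\arg\zeta+j\theta',
\]
with suitable integers $l,m\ge1$ and $j$. Then
\[
\pi^*\lambda_0=(l+j|\zeta|^2)\,d\theta'+m|\zeta|^2d\arg\zeta
\]
extends to a smooth contact form $\widehat\lambda_0$ on $\widehat M$.

Away from $\widehat L$, the first derivatives of $\pi$ are bounded, and the second derivatives are $O(1/|\zeta|)$, with unbounded terms only in the $z$-component. The derivatives of $f$ in the $z$-directions are $O(|z|)$. Hence $f\circ\pi$ has bounded first and second derivatives off $\widehat L$, and so is of class $C^{1,1}$. The Reeb vector field of $\widehat\lambda=(f\circ\pi)\widehat\lambda_0$ is therefore Lipschitz, and its flow covers $\phi_\lambda$. Proposition \ref{prop:growth} applies to $\widehat\lambda$, with a constant $a$ that depends only on $(\widehat M,\widehat\lambda_0)$.

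The map $\pi$ has finite fibres, so $h_{top}(\phi_{\widehat\lambda})=h_{top}(\phi_\lambda)$ by \cite[Theorem 17]{Bo}. This gives the first inequality of the theorem. The Reeb orbits in $\widehat L$ account for $O(T)$ homotopy classes of action $\le T$, and all other orbits project to $M\setminus L$. Hence
\[
N_T(\widehat\lambda,\emptyset)\le\deg(\pi)\,N_T(\lambda,L)+O(T),
\]
which gives the second inequality. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec:thm2}

A Reeb flow is \textit{Bott integrable} if it preserves a Morse--Bott function. Such a flow has zero topological entropy, by a theorem of Paternain \cite{Pa}; see also \cite{GHS1}. Geiges, Hedicke and Sa\u{g}lam proved the following two results.
\begin{itemize}
\item Every closed oriented graph manifold carries a Bott integrable Reeb flow \cite[Theorem 1.3]{GHS1}.
\item An overtwisted contact structure on a closed 3-manifold has a Bott integrable Reeb flow if and only if the Poincar\'e dual of its Euler class is represented by a graph link \cite[Theorem 1.2]{GHS2}.
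\end{itemize}
The first result and Theorem \ref{thm1} with $L=\emptyset$ prove (1). The second result proves (3).

For (2), let $\lambda$ be a contact form on $(M,\xi)$ with $h_{top}(\phi_\lambda)=0$. Choose $\Gamma$ with $e(\xi)+2\PD(\Gamma)=0$. By Proposition \ref{prop:action} with $Y=M$, we have $\Gamma=\sum m_i[\gamma_i]$ for distinct embedded Reeb orbits $\gamma_i$ and integers $m_i>0$. By Theorem \ref{thm1}, $L=\bigcup\gamma_i$ is a graph link. Replace each $\gamma_i$ by $2m_i$ parallel copies with the opposite orientation. The new link represents $-2\Gamma=\PD(e(\xi))$. Its exterior is obtained from $M_L$ by gluing on products of planar surfaces with a circle, so it is a graph link. If $L$ is empty, then $M$ is a graph manifold and $e(\xi)=0$, and an unknot in a ball will do. \qed

\section{Concluding remarks}\label{sec:remarks}

We have not classified the tight contact structures on graph manifolds that force entropy. The necessary condition in Theorem \ref{thm2}(2) is not sufficient there. The unit cotangent bundle of a surface of genus $\ge2$ satisfies it, and yet all its Reeb flows have positive entropy \cite{MS}. On graph manifolds the criteria of \cite{Al,Al2} thus give information that Theorem \ref{thm1} does not. A natural question is whether every contact structure with a Reeb flow of zero entropy also has a Bott integrable one. By Theorem \ref{thm2}, the answer is yes for overtwisted structures.

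The constant $a$ in Theorem \ref{thm1} is not explicit, since it depends on the covering supplied by Sun's theorem. It would be interesting to bound it from below in terms of the simplicial volume and the local geometry of $\lambda_0$.

\appendix

\section{Three spectral estimates}

We use the standard heat kernel bounds under bounded geometry. For $t\le1$, the heat kernel on functions or forms satisfies
\[
|\nabla_x^jk_t(x,y)|\le C_jt^{-(3+j)/2}e^{-d(x,y)^2/(C_jt)} .
\]
On functions we also have $k_t(x,x)\le C$ for $t\ge1$.

\medskip

\textit{Proof of Lemma \ref{lem:count}:} This is an easy case of the Cwikel--Lieb--Rozenblum bound. Put $U=1+W$, $\mathcal{R}=(\nabla^*\nabla+1)^{-1}$ and $p=7/4$. By the min-max principle, $\nn(H,\Lambda)$ is at most the number of non-positive eigenvalues of $\nabla^*\nabla-W$. By the Birman--Schwinger principle, this is the number of eigenvalues $\ge1$ of $U^{1/2}\mathcal{R}U^{1/2}$. The Araki--Lieb--Thirring inequality \cite{Ar} gives
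\[
\nn(H,\Lambda)\le\Tr\big(U^{1/2}\mathcal{R}U^{1/2}\big)^p\le\Tr\big(U^{p/2}\mathcal{R}^pU^{p/2}\big).
\]
The heat kernel of $\nabla^*\nabla$ is dominated by the scalar one \cite{HSU}. So the kernel of $\mathcal{R}^p$ is bounded on the diagonal by $C\int_0^\infty t^{p-1}e^{-t}(1+t^{-3/2})\,dt$, which is finite because $p>3/2$. \qed

\medskip

\textit{Proof of Lemma \ref{lem:perturb}:} Let $H'$ be obtained from $H$ by replacing each eigenvalue in $[-\Lambda,\Lambda]$ with $\Lambda$. Then $\|K\varphi\|\le\frac23\|H'\varphi\|$, so $H'+tK$ is invertible for $0\le t\le1$. Hence
\[
\sfl(H,H+K)=\sfl(H,H')-\sfl(H+K,H'+K).
\]
The operator $H'-H$ is non-negative and has rank at most $\nn(H,\Lambda)$. So both terms on the right lie between $0$ and $\nn(H,\Lambda)$. \qed

\medskip

\textit{Proof of Lemma \ref{lem:dirac}:} Write $F=F_{B^t}$ and $p=7/4$. The plan is to enlarge the metric where $F$ is large, and then to apply the Cheeger--Gromov bound for eta invariants.

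\textbf{Step 1: a conformal change.} Fix a uniform $s_0\le1$ below the injectivity radius, and define
\[
\varrho(x)=\sup\Big\{s\le s_0:\ s^{1/2}\int_{\mathbb{B}(x,s)}|F|^p\le1\Big\},
\]
where $\mathbb{B}(x,s)$ is the metric ball. The function $\varrho$ is positive, and it is 1-Lipschitz by the inclusions between balls. If $\varrho(x)<s_0$, then equality holds in the defining condition at $s=\varrho(x)$. By Fubini's theorem,
\[
\begin{aligned}
\int\varrho^{-3}&\le s_0^{-3}V+\int_Y\varrho(x)^{-5/2}\int_{\mathbb{B}(x,\varrho(x))}|F(y)|^p\,dy\,dx\\
&\le s_0^{-3}V+\int_Y|F(y)|^p\int_{\mathbb{B}(y,s_0)}d(x,y)^{-5/2}\,dx\,dy\ \le\ C\int(1+|F|^p).
\end{aligned}
\]
Take a Whitney partition of unity subordinate to a cover of bounded multiplicity by balls $\mathbb{B}(x_i,\varrho(x_i)/10)$. It produces a smooth function $u$, uniformly comparable to $\varrho$, with $|\nabla^ju|\le C_j\varrho^{1-j}$. Rescaling the ball $\mathbb{B}(x,\varrho(x)/2)$ by $\varrho(x)^{-1}$ shows that the metric $g'=u^{-2}g$ has uniformly bounded geometry. Its volume satisfies
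\begin{equation}\label{eq:newvol}
V'\le C\int(1+|F|^p).
\end{equation}
Moreover $|F|_{g'}^p\,d\mathrm{vol}_{g'}=u^{1/2}|F|^p\,d\mathrm{vol}_g$. By the definition of $\varrho$, the $L^p$ norm of $F$ for the metric $g'$ is therefore bounded on every unit ball of $g'$.

The dimension of the kernel of a Dirac operator is conformally invariant. So $\sfl(D_{B_0},D_B)$ does not change along the metrics $u^{-2t}g$, $0\le t\le1$. The number $\CS(B)$ does not involve the metric. From now on we work with $g'$, and by \eqref{eq:newvol} errors of size $O(V')$ are acceptable.

\textbf{Step 2: smoothing the connection.} Let
\[
\alpha=\frac12\,d^*\!\int_0^1e^{-t\Delta}F\,dt,\qquad\widetilde B=B-\alpha .
\]
Since $dF=0$, the curvature of $\widetilde B^t$ is $\widetilde F=e^{-\Delta}F$. By Step 1 and the heat kernel bounds, $\widetilde F$ and its derivatives are uniformly bounded. The kernel of the operator $F\mapsto\alpha$ is $O\big(d(x,y)^{-2}e^{-d(x,y)^2/C}\big)$, and volumes of balls grow at most exponentially. The function $|x|^{-2}$ is locally in $L^{28/19}$, and $1+\frac14=\frac{19}{28}+\frac47$. So Young's inequality bounds the $L^4$ norm of $\alpha$ on every unit ball.

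Cover $Y$ with bounded multiplicity by $O(V')$ unit balls. H\"older's inequality on each ball gives
\[
|\CS(B)-\CS(\widetilde B)|=\frac14\Big|\int\alpha\wedge(F+\widetilde F)\Big|\le CV'.
\]
Since $4<6$, the Sobolev and Kato inequalities on these balls give
\[
\|\rho(\alpha)\varphi\|\le\tfrac13\|\nabla_{\widetilde B}\varphi\|+C\|\varphi\|\le\tfrac13\|D_{\widetilde B}\varphi\|+C\|\varphi\| ,
\]
where the second inequality is the Weitzenb\"ock formula. Lemmas \ref{lem:perturb} and \ref{lem:count} now yield $|\sfl(D_{\widetilde B},D_B)|\le CV'$.

\textbf{Step 3: connections of bounded curvature.} Let $\eta$ be the eta invariant and $h$ the dimension of the kernel, both taken over $\mathbb{C}$. The Atiyah--Patodi--Singer theorem \cite{APS} on $[0,1]\times Y$ gives
\[
\sfl(D_{B_0},D_{\widetilde B})=\frac{\CS(\widetilde B)}{2\pi^2}+(\eta+h)(D_{\widetilde B})-(\eta+h)(D_{B_0}).
\]
Both connections have curvature bounded together with its derivatives. For such a Dirac operator $D$ one has $|\eta|+h\le CV'$, as in \cite{CG,Ra}. Indeed,
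\[
\eta(D)=\frac1{\sqrt\pi}\int_0^\infty t^{-1/2}\Tr\big(De^{-tD^2}\big)\,dt .
\]
For $t\le1$, the pointwise trace of $De^{-tD^2}$ is $O(t^{1/2})$ by Bismut and Freed \cite[Theorem 2.4]{BF}. The constant is uniform, because the remainder in the heat kernel expansion is controlled by the bounds on the geometry and on the curvature of the connection. The contribution of $t\ge1$, together with $h$, is at most $\Tr e^{-D^2}\le CV'$. Combining the three steps proves the lemma. \qed

\end{document}
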